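\documentclass[11pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[mathscr]{euscript}
\usepackage[OT2,T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{hypo}[prop]{Hypothesis}
\newtheorem*{mainthm}{Theorem~\ref{thm:main}}
\newtheorem*{corofermat}{Corollary~\ref{coro:fermat}}

\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{remark}[prop]{Remark}
\newtheorem{exm}{Example}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
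\newcommand{\norm}{\mathscr N}
\newcommand{\Om}{\mathscr O}
\newcommand{\LL}{\mathscr L}
\newcommand{\UU}{\mathscr U}
\newcommand{\XX}{\mathscr X}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\bn}{\mathbf n}
\newcommand{\id}[1]{\mathfrak{#1}}
\newcommand{\ur}{\mathrm{ur}}

\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\title[Cubic twists of rank one]{On cubic twists of rank one of elliptic curves over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove that every elliptic curve with $j$-invariant $0$ over a
  number field $K$ has infinitely many cubic twists whose Mordell--Weil
  group has rank exactly one over the ring of $K$-endomorphisms. No
  hypothesis is made on the field or on the curve. As an application, if
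  $\sqrt{-3}\notin K$ and $m$ is large enough, infinitely many curves
  $x^3+y^3=n$ over $K$ have rank one and $3$-primary Tate--Shafarevich
  group $(\ZZ/3)^{2m}$.
\end{abstract}

\maketitle

\section*{Introduction}

The rank of an elliptic curve over a number field $K$ is bounded from
above by descent, and from below by exhibiting points. To find curves of
rank zero in a family of twists the first tool is enough, as in the work
of Mazur and Rubin \cite{MR10}. Rank one is harder, since a Selmer class
is not known to come from a point. Over $\QQ$ the gap is filled by
Heegner points, but these are not available over a general number field.
There one has to work among the few twists which carry an explicit point,
and to control their Selmer groups.

That every number field has an elliptic curve of rank one was proved only
recently, by Koymans and Pagano \cite{KP25} and by Zywina \cite{Zyw25},
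combining descent with additive combinatorics as in \cite{KP24} (see also
\cite{KM,Zyw26}). The finer question is whether a \emph{given} curve has
a twist of rank one. In \cite{KP25} it is answered for the quadratic
twists of curves with full rational $2$-torsion and enough primes of split
multiplicative reduction, and the problem of removing the last condition
is raised. For quadratic twists some hypothesis is expected to be needed,
because all of them may have root number $+1$ \cite{DD}.

Here we answer the question for cubic twists, where no hypothesis turns
out to be needed. Fix $k\in K^\times$, and for
$n\in K^\times/(K^\times)^3$ consider
\[
  E_n: y^2=x^3+kn^2 .
\]
Every family of cubic twists of an elliptic curve has this form. Let
$\omega$ be a primitive cube root of unity. The ring $\End_K(E_n)$ is
$\ZZ[\omega]$ if $\omega\in K$, and $\ZZ$ otherwise. Denote by
$\id{f}(n)$ the product of the primes $\id{p}$ with
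$3\nmid\ord_{\id{p}}(n)$.

\begin{mainthm}
  Let $K$ be a number field and let $k\in K^\times$. For large $Y$ there
  are $\gg Y^{2/3}/(\log Y)^{19}$ classes $n\in K^\times/(K^\times)^3$
  with $N\id{f}(n)\le Y$ such that $E_n(K)$ has rank one over
  $\End_K(E_n)$ and $\Sha(E_n)[3^\infty]$ is finite. One can also require
  $\Sha(E_n)[3]=0$, unless $\omega\notin K$ and $-3k$ is a square in $K$.
\end{mainthm}

For $K=\QQ$ more is known. By \cite{ABS} a positive proportion of the
$E_n$ have $2$-Selmer rank one, and in many families (in all of them,
granting the converse theorem announced in \cite{OA}) a positive
proportion have rank one. Over general number fields the closest results
concern the case where $\omega\in K$ and $k$ is a square. In that case
twists of positive rank are produced in \cite{ABHS} from a linear
equation in three primes, and a twist of rank one over $\ZZ[\omega]$ is
constructed in \cite[Appendix A]{H10}. We claim no novelty for the
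existence of rank one twists in that case.

The remaining cases present two difficulties. First, the twists with an
obvious point are those with $n=v(u^2-kv^2)$. When $k$ is not a square
this form does not split, and the theorem of Kai \cite{Kai23} on prime
values of linear forms does not apply. Simultaneous prime values of linear
and quadratic forms are studied in \cite{FI,GS,AW}. We need less, but over
any number field and with Chebotarev conditions. We write
$u+v\sqrt{k}$ as a product of a large prime and a very small one, and we
make $v$ prime by a second moment argument. This $v$ is chosen so that its
local cohomology vanishes, and then it has no effect on the Selmer group.

Second, when $k$ or $-3k$ is a square and $\omega\notin K$, descent by the
$3$-isogeny may give a large bound for \emph{every} twist
(Example~\ref{exm:large}). We then control a second descent as well, by
varying the Cassels--Tate pairing in the manner introduced for quadratic
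twists by Smith \cite{Smi} and Morgan \cite{Mor}. This gives the following
statement on sums of two cubes; see \cite{WZ} for twists of rank two over
$\QQ$ with the same Tate--Shafarevich groups.

\begin{corofermat}
  Let $K$ be a number field with $\omega\notin K$. For every sufficiently
  large integer $m$ there are infinitely many $n\in K^\times/(K^\times)^3$
  for which the elliptic curve $x^3+y^3=n$ has rank one over $K$ and
  $3$-primary Tate--Shafarevich group isomorphic to $(\ZZ/3)^{2m}$.
\end{corofermat}

Section 1 is local: it describes the images of the Kummer maps and the
local terms of the second descent. In Section 2 we bound the Selmer groups
of a twist in terms of two fixed finite groups. Section 3, which does not
depend on the first two, produces the primes (Theorem~\ref{thm:primes}).
The main theorem and its corollary are proved in Section 4, and Section 5
gives two examples.

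\section{Descent by a $3$-isogeny}

Let $K$ be a field of characteristic zero with absolute Galois group
$G_K$, and let $k\in K^\times$. Fix $\sqrt{k}$ and $\sqrt{-3}$ in
$\bar K$, and let $\chi,\varepsilon:G_K\to\{\pm1\}$ be the characters
giving the action on them. For $n\in K^\times$, the point $(0,n\sqrt{k})$
generates the kernel of a $3$-isogeny
\[
  \phi:E_n\longrightarrow E_n':y^2=x^3-27kn^2 .
\]
This identifies $E_n[\phi]$ with $M=\FF_3(\chi)$. The Weil pairing
identifies the kernel of the dual isogeny $\hat\phi$ with
$M^*=\Hom(M,\mu_3)\simeq\FF_3(\chi\varepsilon)$. Neither module depends on
$n$. Let
\[
  \LL(n)\subset H^1(K,M),\qquad \LL^*(n)\subset H^1(K,M^*)
\]
be the images of $E'_n(K)$ and of $E_n(K)$ under the Kummer maps. They are
the kernels of the maps to $H^1(K,E_n)$ and to $H^1(K,E_n')$, and they
depend only on $n$ modulo cubes. All dimensions below are over $\FF_3$.

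\begin{remark}
\label{rem:selfdual}
  If $\omega\in K$ then $-27$ is a sixth power. Hence there is an
  isomorphism $E_n\simeq E'_n$, and it maps $E_n[\phi]$ onto
  $E_n'[\hat\phi]$. Since an isomorphism $M\simeq M^*$ is unique up to
  sign, any such isomorphism maps $\LL(n)$ onto $\LL^*(n)$ for all $n$.
\end{remark}

\subsection{The case $K$ is a $p$-adic field}
Let $K$ be a finite extension of $\QQ_p$. Then $\LL(n)$ and $\LL^*(n)$ are
exact annihilators of each other under local Tate duality (see
\cite[Chapter I]{Mil}). If $6k$ is a unit, the same holds for the
unramified subgroups $H^1_\ur(K,M)$ and $H^1_\ur(K,M^*)$, whose dimensions
are those of $H^0(K,M)$ and $H^0(K,M^*)$.

\begin{lemma}
\label{lemma:local}
  Suppose that $6k$ is a unit in $K$.
  \begin{enumerate}
  \item If $3\mid\ord(n)$, then $\LL(n)$ and $\LL^*(n)$ are the
    unramified subgroups.
  \item If $3\nmid\ord(n)$, then every torsion point of $E_n(K)$ of order
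    prime to $p$ lies in $E_n[\phi]$.
  \item If $3\nmid\ord(n)$, then $\LL(n)$ and $\LL^*(n)$ contain no
    non-zero unramified class.
  \item If $\chi=\varepsilon=1$, every line of $H^1(K,M)$ other than
    $H^1_\ur(K,M)$ equals $\LL(n)$ for some $n$ with $\ord(n)=1$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  In (1) both curves have good reduction. Suppose that $3\nmid\ord(n)$.
  As $E_n$ is a ramified cubic twist of $E_1$, inertia acts on its torsion
  of order prime to $p$ through the full group generated by
  $(x,y)\mapsto(\omega x,y)$. The fixed points of this automorphism form
  $E_n[\phi]$. This proves (2), and likewise for $E_n'$.

  Suppose also that $\chi=\varepsilon=1$. Then $E_n(K)[3^\infty]=E_n[\phi]$
  and $E'_n(K)[3^\infty]=E'_n[\hat\phi]$, so $E_n'(K)/\phi E_n(K)$ has
  order $3$ and is generated by $E'_n[\hat\phi]$. Therefore $\LL(n)$
  consists of the homomorphisms $G_K\to\FF_3$ which factor through the
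  Galois group of
  \[
    K(E_n[3])=K\bigl(\sqrt[3]{4kn^2}\bigr),
  \]
  and the same is true of $\LL^*(n)$. This extension is ramified, and all
  three ramified cubic extensions occur as $n$ runs over the uniformizers.
  We get (4), and (3) in this case. In general (3) follows by restriction
  to $K(\omega,\sqrt{k})$, which has degree prime to $3$ over $K$.
\end{proof}

\subsection{The case $k=1$}
\label{ss:second}
We need an explicit obstruction to lifting a class from $M^*$ to $E_n[3]$.
It is the Cassels--Tate pairing (compare \cite{MS,Mor}), but we prove
directly the few properties that we use. For the moment $K$ is again any
field of characteristic zero.

Choose $\varrho$ with $\varrho^3=4n^2$. Then $P_1=(0,n)$ and
$P_2=(-\varrho,n\sqrt{-3})$ form a basis of $E_n[3]$. If $(n',\varrho')$
is another such pair and $\lambda=n'\varrho/(n\varrho')$, the isomorphism
$(x,y)\mapsto(\lambda^2x,\lambda^3y)$ maps one basis to the other. So the
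element $\phi(P_2)$ of $M^*=\mu_3$ does not depend on $(n,\varrho)$, and
we use it to identify $\mu_3$ with $\FF_3(\varepsilon)$. For the same
reason $(x,y)\mapsto(\omega x,y)$ sends $P_2$ to $P_2\pm P_1$, with a sign
independent of $(n,\varrho)$. Write
\[
  \sigma P_2=\varepsilon(\sigma)\bigl(P_2+c(\sigma)P_1\bigr),
  \qquad\sigma\in G_K.
\]
Then $c$ is a cocycle with values in $\FF_3(\varepsilon)$. Restricting to
$K(\omega)$ we see that its class is the Kummer class of $4n^2$, up to a
fixed sign.

Let $a,b$ be $1$-cocycles with values in $\FF_3(\varepsilon)$, and let
$\gamma$ be a $1$-cochain with values in $\FF_3$ such that
$d\gamma=a\cup b$. A \emph{lift} of $a$ is a cocycle $z=sP_1+aP_2$ with
values in $E_n[3]$. The cocycle condition reads $ds=-c\cup a$. Since
$d(c\cup\gamma)=-c\cup a\cup b$, the cochain
\[
  \Theta(z)=s\cup b-c\cup\gamma
\]
is a $2$-cocycle with values in $\FF_3(\varepsilon)=\mu_3$.

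Now let $K$ be $p$-adic, and suppose that the classes of $a$ and $b$ lie in
$\LL^*(n)$. Then $a$ has a lift $z$ whose class is in the image of
$E_n(K)\to H^1(K,E_n[3])$. We put
\[
  t(n;a,b,\gamma)=\inv\Theta(z)\in\tfrac13\ZZ/\ZZ=\FF_3 .
\]

\begin{lemma}
\label{lemma:t}
  The value $t(n;a,b,\gamma)$ is independent of $z$ and $\varrho$, and
  depends on $n$ only modulo cubes. Suppose moreover that $p\ge5$ and that
  $a,b,\gamma$ factor through the unramified quotient of $G_K$, with
  Frobenius element $\sigma$.
  \begin{enumerate}
  \item If $3\mid\ord(n)$, then $t(n;a,b,\gamma)=0$.
  \item If $\ord(n)=1$ and $\varepsilon(\sigma)=-1$, then
    \[
      t(n;a,b,\gamma)=\kappa\bigl(\gamma(\sigma)-a(\sigma)b(\sigma)\bigr),
    \]
    where $\kappa=\pm1$ is an absolute constant.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Two choices of $z$ differ by $s'P_1$, where $s'$ is a cocycle which
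  becomes trivial in $H^1(K,E_n)$. Its class lies in $\LL(n)$, so
  $\inv(s'\cup b)=0$. A change of $\varrho$ replaces $P_2$ by $P_2+jP_1$
  for some $j$, which we view in $\FF_3(\varepsilon)$. It replaces $s$ by
  $s-j\cup a$ and $c$ by $c+dj$, so it subtracts the coboundary
  $d(j\cup\gamma)$ from $\Theta(z)$. If $n'/n$ is a cube, we may choose
  $\varrho'$ so that $\lambda\in K$, and then the two computations are
  identical.

  In (1) the curve has good reduction, so $c$ and $z$ are unramified. Then
  $\Theta(z)$ is inflated from $\hat\ZZ$, and its class is trivial.

  In (2) we have $a=dj$ with $j=a(\sigma)$, because
  $\varepsilon(\sigma)-1=1$ in $\FF_3$. We can take $z=d(jP_2)$, for which
  $s=c\cup j$. Then $\Theta(z)=c\cup\psi$, where $\psi=j\cup b-\gamma$ is
  an unramified homomorphism $G_K\to\FF_3$. By local class field theory
  the invariant is $\ord(4n^2)\psi(\sigma)$, up to a fixed sign.
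\end{proof}

\section{Selmer groups of twists}

From here on $K$ is a number field of degree $d$, with ring of integers
$\Om$. We add a subscript $w$ to the objects of Section 1 attached to a
completion $K_w$. The archimedean places have trivial $H^1$ and impose no
condition. Write $\Sel(n)\subset H^1(K,M)$ and
$\Sel^*(n)\subset H^1(K,M^*)$ for the groups defined by the local
conditions $\LL_w(n)$ and $\LL^*_w(n)$. We use two standard facts. The
sequence
\begin{equation}
\label{eq:exact}
  \Sel(n)\longrightarrow\Sel_3(E_n)\longrightarrow\Sel^*(n)
\end{equation}
is exact, and
\begin{multline}
\label{eq:rank}
  \dim\Sel(n)+\dim\Sel^*(n)=\rank_\ZZ E_n(K)+\dim H^0(K,M\oplus M^*)\\
  +\dim\Sha(E_n)[\phi]+\dim\Sha(E'_n)[\hat\phi].
\end{multline}
The main theorem will be reduced to the following situation, which we
assume in Sections 2 and 3.

\begin{hypo}
\label{hypo:k}
  Either $k=1$, or $k\in\Om$ is not a square in $K(\omega)$.
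\end{hypo}

\begin{defi}
  A \emph{local datum} $\bn$ consists of a finite set $S$ of places,
  containing the archimedean ones and those dividing $6k$, and of an
  element $n_w\in K_w^\times$ for each finite $w\in S$. We put
  \[
    H(\bn)=\{x\in H^1(K,M): x\text{ is unramified outside }S,\
    x_w\in\LL_w(n_w)\text{ for }w\in S\},
  \]
  and we define $H^*(\bn)\subset H^1(K,M^*)$ in the same way. Their
  dimensions, which are finite, are denoted $h$ and $h^*$. An element
  $n\in K^\times$ \emph{agrees} with $\bn$ if $n/n_w$ is a cube in $K_w$
  for every finite $w\in S$. In that case $R(n)$ is the set of primes
  outside $S$ which divide $\id{f}(n)$.
\end{defi}

By Lemma~\ref{lemma:local}(1), the groups $H(\bn)$ and $H^*(\bn)$ do not
change if we add to $S$ a place $w$ with $3\mid\ord_w(n_w)$.

\begin{prop}
\label{prop:bound}
  Let $n$ agree with $\bn$. Let $Z\subset H(\bn)$ and
  $Z^*\subset H^*(\bn)$ be the subgroups of classes which are trivial at
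  every prime of $R(n)$. Then $Z\subset\Sel(n)$, $Z^*\subset\Sel^*(n)$,
  and
  \begin{align*}
    \dim\Sel(n)/Z&\le\sum_{\id{p}\in R(n)}\dim H^0(K_{\id{p}},M^*)
      -\dim H^*(\bn)/Z^*,\\
    \dim\Sel^*(n)/Z^*&\le\sum_{\id{p}\in R(n)}\dim H^0(K_{\id{p}},M)
      -\dim H(\bn)/Z.
  \end{align*}
\end{prop}
\begin{proof}
  The local conditions of $\Sel(n)$ and $H(\bn)$ coincide outside $R(n)$.
  By Lemma~\ref{lemma:local}(3), $Z$ is the kernel of
  \[
    \Sel(n)\longrightarrow\bigoplus_{\id{p}\in R(n)}
    H^1(K_{\id{p}},M)/H^1_\ur(K_{\id{p}},M).
  \]
  The target is dual to $\bigoplus_{\id{p}}H^1_\ur(K_{\id{p}},M^*)$. By
  the reciprocity law, the image of $\Sel(n)$ annihilates the image of
  $H^*(\bn)$ in the latter group. This gives the first inequality, and the
  second one is symmetric.
\end{proof}

Note that a prime with $\chi(\id{p})=-1$ and $\varepsilon(\id{p})=1$
contributes nothing to these bounds.

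\subsection{Choosing the local datum}
We adjust $h$ and $h^*$ one prime at a time, by the method of \cite{MR10}.
If a prime acts trivially on the module, an unramified local class is
determined by its value at Frobenius. The next lemma and Chebotarev's
theorem thus allow us to prescribe localizations.

\begin{lemma}
\label{lemma:cheb}
  Let $W$ be $M$ or $M^*$, and let $H\subset H^1(K,W)$ be a finite
  subgroup. Let $\sigma_0\in\Gal(K(\omega,\sqrt{k})/K)$ act trivially on
  $W$. Then every homomorphism $H\to W$ is the evaluation at some
  $\sigma\in G_K$ lifting $\sigma_0$.
\end{lemma}
\begin{proof}
  The field $K_1=K(\omega,\sqrt k)$ has degree prime to $3$ over $K$, so
  $H$ injects into $\Hom(G_{K_1},W)$. As $W$ has order $3$, the evaluation
  map $G_{K_1}\to\Hom(H,W)$ is onto. Now multiply any lift of $\sigma_0$
  by a suitable element of $G_{K_1}$.
\end{proof}

\begin{prop}
\label{prop:datum}
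  There is a local datum with the following dimensions:
  \begin{enumerate}[\upshape(a)]
  \item $h=1$, if $k\ne1$ and $\omega\in K$;
  \item $h=3$, if $k=1$ and $\omega\in K$;
  \item $h=1$ and $h^*=0$, if $k\neq1$ and $\omega\notin K$;
  \item $h=3$ and $h^*=2m$, if $k=1$ and $\omega\notin K$, where $m$ is
    any sufficiently large integer.
  \end{enumerate}
\end{prop}
\begin{proof}
  Start with any datum. We add to $S$ a prime $\id{q}$, with
  $\ord_{\id{q}}(n_{\id{q}})=1$. Let $\tilde H\supset H(\bn)$ be the group
  obtained by dropping the condition at $\id{q}$. By Poitou--Tate duality
  \cite[Theorem 2.3.4]{MR04}, the image of $\tilde H$ in
  $H^1(K_{\id{q}},M)/H^1_\ur(K_{\id{q}},M)$ is the annihilator of the
  image of $H^*(\bn)$. The same holds with $M$ and $M^*$ exchanged. We
  obtain four operations, and Lemma~\ref{lemma:cheb} supplies the primes.

  (i) Let $\chi(\id{q})=\varepsilon(\id{q})=1$, with $H(\bn)$ and
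  $H^*(\bn)$ trivial at $\id{q}$. The image of $\tilde H$ in
  $H^1(K_{\id{q}},M)$ is then a ramified line. By
  Lemma~\ref{lemma:local}(4) we can make $\LL_{\id{q}}(n_{\id{q}})$ equal
  to it. This raises $h$ by one.

  (ii) Suppose that $\omega\in K$ and $h>0$. Let $\chi(\id{q})=1$, with
  $H(\bn)$ non-trivial at $\id{q}$. By Remark~\ref{rem:selfdual} so is
  $H^*(\bn)$, hence $\tilde H=H(\bn)$. By Lemma~\ref{lemma:local}(3), $h$
  drops by one.

  (iii) Suppose that $\omega\notin K$, and let $\chi(\id{q})=1$ and
  $\varepsilon(\id{q})=-1$. Both local groups $H^1$ have dimension one,
  and that of $M$ is unramified. So $\LL_{\id{q}}(n_{\id{q}})=0$ and
  $\LL^*_{\id{q}}(n_{\id{q}})=H^1(K_{\id{q}},M^*)$. The pair $(h,h^*)$
  becomes $(h-1,h^*)$ if $H(\bn)$ is non-trivial at $\id{q}$, and
  $(h,h^*+1)$ otherwise. The first outcome can be arranged if $h>0$, and
  the second one always.

  (iv) Suppose that $\omega\notin K$ and $k\ne1$, and let
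  $\chi(\id{q})=\varepsilon(\id{q})=-1$. This is (iii) with $M$ and $M^*$
  exchanged. We can reach $(h,h^*-1)$ if $h^*>0$, and $(h+1,h^*)$ always.

  Cases (a) and (b) follow from (i) and (ii), and case (c) from (iii) and
  (iv). In case (d), use (i) to get $h\ge3$, and then (iii) to lower $h$
  and to raise $h^*$.
\end{proof}

\subsection{The second descent}
\label{ss:pairing}
Suppose that $k=1$ and $\omega\notin K$, and let $\bn$ be a local datum.
For $a,b\in H^*(\bn)$ the class $a\cup b\in H^2(K,\FF_3)$ is zero. Indeed,
this can be checked over $K(\omega)$, where it is a Brauer class. At each
place of $K(\omega)$ the classes $a$ and $b$ lie in a common Kummer image,
which is isotropic by Remark~\ref{rem:selfdual}.

Identify $H^*(\bn)$ with a space of cocycles by choosing a linear section.
Choose cochains $\gamma_{a,b}$, bilinear in $(a,b)$, with
$d\gamma_{a,b}=a\cup b$. Let $\Omega/K$ be a finite Galois extension
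containing $\omega$ through which all these functions factor. Enlarge $S$,
without changing $H(\bn)$ and $H^*(\bn)$, so that $\Omega/K$ is unramified
outside $S$. Fix embeddings $\bar K\to\bar K_w$ for $w\in S$. For
$\sigma\in G_K$, define bilinear forms on $H^*(\bn)$ by
\[
  B_{\bn}(a,b)=\sum_{w\in S\text{ finite}}t_w(n_w;a,b,\gamma_{a,b}),
  \qquad
  \beta_\sigma(a,b)=\kappa\bigl(\gamma_{a,b}(\sigma)-a(\sigma)b(\sigma)\bigr).
\]
The first one is bilinear because the lifts can be chosen linearly in $a$.
The second one depends only on the image of $\sigma$ in $\Gal(\Omega/K)$.

\begin{prop}
\label{prop:pairing}
  Let $n$ agree with $\bn$, and suppose that $\ord_{\id{p}}(n)=1$ and
  $\varepsilon(\id{p})=-1$ for all $\id{p}\in R(n)$. Then
  $H^*(\bn)\subset\Sel^*(n)$. Let $\sigma_{\id{p}}\in\Gal(\Omega/K)$ be
  any Frobenius element at $\id{p}$. If the form
  \[
    B=B_{\bn}+\sum_{\id{p}\in R(n)}\beta_{\sigma_{\id{p}}}
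  \]
  is non-degenerate, then the image of $\Sel_3(E_n)$ in $\Sel^*(n)$ meets
  $H^*(\bn)$ trivially.
\end{prop}
\begin{proof}
  The inclusion holds because $H^1_\ur(K_{\id{p}},\mu_3)=0$ for
  $\id{p}\in R(n)$. Choose the embedding at each such $\id{p}$ so that its
  Frobenius is $\sigma_{\id{p}}$. Suppose that $a\in H^*(\bn)$ has a lift
  $z$ whose class is in $\Sel_3(E_n)$, and let $b\in H^*(\bn)$. The global
  Brauer class $\Theta(z)$ has invariant $t_w(n;a,b,\gamma_{a,b})$ at
  every finite place $w$, and is trivial at the archimedean ones. The sum
  of the invariants is zero, and by Lemma~\ref{lemma:t} it equals
  $B(a,b)$. As $b$ is arbitrary, $a=0$.
\end{proof}

\begin{lemma}
\label{lemma:commutator}
  Suppose that $h^*$ is even. For every bilinear form $B_0$ on $H^*(\bn)$
  and every $\sigma\in G_K$, there is $\tau$ in the commutator subgroup of
  $G_K$ such that $B_0+\beta_{\tau\sigma}$ is non-degenerate.
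\end{lemma}
\begin{proof}
  For $\tau_1\in G_{K(\omega)}$ and $\tau_2\in G_K$ we have
  \[
    \gamma_{a,b}(\tau_1\tau_2)=\gamma_{a,b}(\tau_1)+\gamma_{a,b}(\tau_2)
    -a(\tau_1)b(\tau_2).
  \]
  Every $a$ vanishes on the commutator subgroup of $G_{K(\omega)}$. So on
  this subgroup $\tau\mapsto\beta_\tau$ is additive, and
  $\beta_{\tau\sigma}=\beta_\tau+\beta_\sigma$. If $\tau_1,\tau_2\in
  G_{K(\omega)}$ and $\tau_1\tau_2=\tau\tau_2\tau_1$, the same identity
  gives
  \[
    \beta_\tau(a,b)=\kappa\bigl(a(\tau_2)b(\tau_1)-a(\tau_1)b(\tau_2)\bigr).
  \]
  By Lemma~\ref{lemma:cheb} these forms span all the alternating forms.

  It remains to see that any square matrix of even size over $\FF_3$
  becomes invertible after adding an alternating one. We can make it block
  triangular with diagonal blocks of size two. Adding
  $\left(\begin{smallmatrix}0&x\\-x&0\end{smallmatrix}\right)$ to such a
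  block gives a determinant which is monic of degree two in $x$, hence
  non-zero for some $x\in\FF_3$.
\end{proof}

\section{Prime values of a bilinear form}

Let $A=K[\theta]$ be the quadratic algebra with $\theta^2=k$. It is the
field $K(\sqrt{k})$ if $k\neq1$, and $K\times K$ if $k=1$. For
$\alpha=u+v\theta$ put $\iota(\alpha)=v$ and $\norm(\alpha)=u^2-kv^2$.

Let $S$ be a finite set of places containing the archimedean ones and
those dividing $6k$. Then $1,\theta$ is a basis of the $S$-integers of $A$
over those of $K$. Let $\Omega/K$ be a finite Galois extension, unramified
outside $S$ and containing $\sqrt k$ and $\omega$. For a finite
$K$-algebra $F$ write
\[
  F_S=\prod_{w\in S}F\otimes_KK_w=F_f\times F_\infty,
\]
separating the finite places from the archimedean ones. Let
$U_\Omega\subset\Omega_S^\times$ be the group of elements whose finite
components are units. For a field $K\subset F\subset\Omega$ put
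$U_F=N_{\Omega/F}(U_\Omega)$, an open subgroup of $F_S^\times$. If
$A=K\times K$ put $U_A=U_K\times U_K$.

\begin{defi}
  Let $K\subset F\subset\Omega$. An \emph{$S$-prime} of $F$ is an element
  of $F^\times$ whose divisor outside $S$ is a single prime ideal, of prime
  norm. Its \emph{type} is the Frobenius class in $\Gal(\Omega/K)$ of the
  prime of $K$ below this ideal. An $S$-prime of $K\times K$ is a pair of
  $S$-primes of $K$, and its type is the pair of their types.
\end{defi}

Every coset of $U_F$ in $F_S^\times$ contains an $S$-prime. This follows
from weak approximation, since every narrow ray class contains ideals of
prime norm.

\begin{thm}
\label{thm:primes}
  Let $\xi_0,\eta_0$ be $S$-primes of $A$ and let $v_0$ be an $S$-prime of
  $K$. Suppose that $\alpha\in\xi_0\eta_0U_A$ satisfies
  $\iota(\alpha)\in v_0U_K$, and let $\UU\subset A_f$ be a neighbourhood
  of its finite part. Then for every large $T$ there are an $S$-prime
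  $\xi$ of $A$ and $\gg T^{2d}/(\log T)^3$ $S$-primes $\eta$ of $A$ such
  that:
  \begin{enumerate}
  \item $\xi\eta\in\UU$, and $v=\iota(\xi\eta)$ is an $S$-prime of $K$;
  \item $\xi,\eta,v$ have the same types as $\xi_0,\eta_0,v_0$;
  \item the primes of $K$ below $\xi,\eta,v$ (five if $k=1$, three
    otherwise) are distinct, their residue characteristics are not all
    equal, and the product of their norms is $\ll T^{3d}(\log T)^{24}$.
  \end{enumerate}
  Each set of primes in \textup{(3)} arises from $O(1)$ of these $\eta$.
\end{thm}

The proof needs weights which detect $S$-primes of a given type. We build
them from the following theorem of Mitsui \cite{Mit}. For this formulation
see \cite[Theorems 1.2.1 and 3.1.1]{Kai22}; in our range the term coming
from an exceptional zero is absorbed by Siegel's bound.

\begin{thm}[Mitsui]
\label{thm:mitsui}
  Let $F$ be a number field and $\id{a}$ a fractional ideal. There is
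  $c>0$ with the following property. Let $B>0$, let $C$ be a convex open
  subset of the ball of radius $T$ in $F\otimes_\QQ\RR$, let $\id{q}$ be
  an ideal with $N\id{q}\le(\log T)^B$, and let $a$ generate
  $\id{a}/\id{q}\id{a}$. Then
  \[
    \sum_{\varpi}\log N(\varpi\id{a}^{-1})
    =\frac{c\,\vol(C)}{\#(\Om_F/\id{q})^\times}
    +O_{\id{a},B}\Bigl(\frac{T^{[F:\QQ]}}{(\log T)^{B}}\Bigr),
  \]
  where $\varpi$ runs over the elements of $\id{a}\cap C$ in the class $a$
  for which $\varpi\id{a}^{-1}$ is prime.
\end{thm}

For a prime ideal $\id{p}$ outside $S$ and an $S$-integer $x$, put
$e_{\id{p}}(x)=-1$ if $\id{p}\mid x$, and $e_{\id{p}}(x)=1/(N\id{p}-1)$
otherwise. Modulo $\id{p}$, this function has mean $0$ and mean square
$1/(N\id{p}-1)$.

\begin{lemma}
\label{lemma:weights}
  Let $K\subset F\subset\Omega$, let $\pi_0$ be an $S$-prime of $F$, and
  let $\UU_f\times\UU_\infty\subset F_S^\times$ be a compact neighbourhood
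  of a point $z\in\pi_0U_F$. There exist
  \begin{itemize}
  \item a fractional ideal $\id{b}$ supported on $S$, and a coset
    $\Lambda$ of $\id{b}$ in the $S$-integers, whose closure in $F_f$
    contains $z_f$ and lies in $\UU_f$,
  \item a smooth function $\rho\ge0$ on $F_\infty$, supported in
    $\UU_\infty$, with $\rho(z_\infty)>0$,
  \item functions $f_T$ on $\Lambda$ with $0\le f_T\ll\log T$, supported
    on $S$-primes of the type of $\pi_0$ which lie in $T\UU_\infty$,
  \end{itemize}
  with the following property. Let $B>0$, let $\id{q}$ be an ideal with
  $N\id{q}\le(\log T)^B$, let $x\in\Lambda$, and let $\psi$ be a function
  on $F_\infty$ with supremum and Lipschitz constant at most $1$. Then
  \begin{multline}
  \label{eq:SW}
    T^{-[F:\QQ]}\sum_{\pi\in x+\id{q}\id{b}}f_T(\pi)\psi(\pi/T)\\
    =\frac{1}{N\id{q}}\prod_{\id{p}\mid\id{q},\ \id{p}\text{ outside }S}
    \bigl(1+e_{\id{p}}(x)\bigr)\int\rho\psi+O_B\bigl((\log T)^{-B}\bigr),
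  \end{multline}
  for the measure on $F_\infty$ which gives $\id{b}$ covolume one.
\end{lemma}
\begin{proof}
  We use Deuring's reduction to a cyclic extension \cite{Deu}. Let
  $\id{P}$ be a prime of $\Omega$ above that of $\pi_0$, let
  $\sigma\in\Gal(\Omega/K)$ be its Frobenius, and let $F'$ be the fixed
  field of $\sigma$. Then $F\subset F'$, and the prime $\id{p}'$ of $F'$
  below $\id{P}$ has prime norm and Artin symbol $\sigma$ in $\Omega/F'$.
  Suppose that $\varpi\in F'$ lies in $U_{F'}$ and that $\varpi\id{p}'$ is
  an integral ideal of prime norm. Since $\varpi$ is a local norm from
  $\Omega$ at the places above $S$, the reciprocity law shows that
  $\varpi\id{p}'$ also has Artin symbol $\sigma$. Hence
  $\pi_0N_{F'/F}(\varpi)$ is an $S$-prime of the type of $\pi_0$.

  Write $z=\pi_0N_{F'/F}(z')$ with $z'\in U_{F'}$. Choose $\id{b}$ so
  divisible that the closure of $\Lambda$ lies in $\UU_f$ and in the
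  finite part of $\pi_0U_F$. Let $\Phi\ge0$ be a smooth function on
  $F'_\infty$, positive at $z'_\infty$ and supported in a small
  neighbourhood of it. For $\pi\in\Lambda$ define
  \[
    f_T(\pi)=c_0\sum_{\varpi}\Phi\bigl(\varpi/T^{1/[F':F]}\bigr)
    \log N(\varpi\id{p}'),
  \]
  where $\varpi$ runs over the elements as above with
  $\pi_0N_{F'/F}(\varpi)=\pi$, and $c_0>0$ is a constant. The support of
  $\Phi$ is a compact subset of $F_\infty'^\times$, so each ideal comes
  from $O(1)$ elements $\varpi$. Thus $f_T\ll\log T$. The map
  $\pi_0N_{F'/F}$ is a submersion on $F_\infty'^\times$, and we let $\rho$
  be the density of the push-forward of $\Phi$ under it.

  The conditions at the finite places in \eqref{eq:SW} select a set of
  generators of $\id{p}'^{-1}/\id{m}\id{q}\id{p}'^{-1}$, where $\id{m}$ is
  a fixed ideal supported on $S$. The norm maps the finite part of
  $U_{F'}$ onto that of $U_F$. Outside $S$ it is onto on local units,
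  since $F'/F$ is unramified there. A surjection of compact groups
  preserves Haar measure, so the proportion of generators selected is a
  positive constant times the factor in front of the integral in
  \eqref{eq:SW}.

  Cover the support of $\Phi$ by cubes of side $(\log T)^{-B}$. On each of
  them the weight is constant up to $O((\log T)^{-B})$. Apply
  Theorem~\ref{thm:mitsui}, with $\id{a}=\id{p}'^{-1}$ and a larger
  exponent, to each dilated cube and each selected class. The prime ideals
  whose norm is not prime contribute $O(T^{[F:\QQ]/2}\log T)$. This gives
  \eqref{eq:SW} for a suitable $c_0$.
\end{proof}

Taking products of two such weights, the lemma also holds for
$F=K\times K$, with $f_T\ll(\log T)^2$.

\begin{proof}[Proof of Theorem~\ref{thm:primes}]
  We compare the weight of $v$ with a truncated Ramanujan expansion, as in
  \cite{HB}. The difference is treated by a second moment over $\eta$, in
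  the spirit of \cite{SS}. Put
  \[
    X=(\log T)^{8/d},\qquad V=XT,\qquad Q=X^{3d}.
  \]

  Apply Lemma~\ref{lemma:weights} to $v_0$ and the point $\iota(\alpha)$,
  obtaining $\id{b}_3,\Lambda_3,\rho_3$ and a weight $f_3$ with parameter
  $V$. Then apply it to $\xi_0$ and the point $\xi_0$, with parameter $X$,
  and to $\eta_0$ and the point $\alpha/\xi_0$, with parameter $T$. We use
  the indices $1$ and $2$ for these. Choose the last two neighbourhoods so
  small that $\Lambda_1\Lambda_2\subset\UU$, that
  $\iota(\Lambda_1\Lambda_2)\subset\Lambda_3$, and that
  $\rho_3(\iota(xy))\gg1$ for $x,y$ in their archimedean parts.

  Let $\XX$ be the support of $f_1$. If $k=1$, remove from it the $O(X^d)$
  elements whose two components have the same prime. By \eqref{eq:SW},
  \[
    X^{2d}/(\log X)^2\ll\#\XX\ll X^{2d}.
  \]
  An element $\xi\in\XX$ is non-zero modulo every prime $\id{p}\notin S$
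  of $K$. So the linear form $\eta\mapsto\iota(\xi\eta)$ is surjective
  modulo $\id{p}$.

  In what follows $\id{q}$ runs over the squarefree ideals of $K$ prime to
  $S$, and $e_{\id{q}}=\prod_{\id{p}\mid\id{q}}e_{\id{p}}$. For
  $v\in\Lambda_3$ put
  \[
    f^\sharp(v)=\rho_3(v/V)\sum_{N\id{q}\le Q}e_{\id{q}}(v),
    \qquad f^\flat(v)=f_3(v)-f^\sharp(v).
  \]

  \emph{The main term.} Fix $\xi\in\XX$. Let $s_{\id{p}}$ be the mean of
  $e_{\id{p}}(\iota(\xi\eta))$ over the invertible classes $\eta$ modulo
  $\id{p}$, and let $s_{\id{q}}=\prod_{\id{p}\mid\id{q}}s_{\id{p}}$. With
  $q=N\id{p}\ge5$ one finds
  \[
    s_{\id{p}}=\begin{cases}
      -1/(q-1)^2&\text{if }\id{p}\nmid\norm(\xi)\text{ and }\chi(\id{p})=1,\\
      1/(q^2-1)&\text{if }\id{p}\nmid\norm(\xi)\text{ and }\chi(\id{p})=-1,\\
      1/(q-1)&\text{if }\id{p}\mid\norm(\xi).
    \end{cases}
  \]
  The last case occurs at most twice. Hence, uniformly in $\xi$, we have
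  $\prod_{\id{p}}(1+s_{\id{p}})\gg1$ and
  $\sum_{\id{q}}|s_{\id{q}}|N\id{q}^{1/2}\ll1$. It follows that
  $\sum_{N\id{q}\le Q}s_{\id{q}}\gg1$ for large $T$. Summing \eqref{eq:SW}
  for $f_2$ over the classes modulo each $\id{q}$, we get
  \begin{multline}
  \label{eq:main}
    T^{-2d}\sum_{\eta\in\Lambda_2}f_2(\eta)f^\sharp(\iota(\xi\eta))\\
    =\sum_{N\id{q}\le Q}s_{\id{q}}\int\rho_2(y)\rho_3(\iota(\xi y)/X)\,dy
    +o(1)\gg1.
  \end{multline}

  \emph{The function $f^\flat$ in progressions.} Let $\id{d}$ be any ideal
  of $\Om$ with $N\id{d}\le Q$, and let $x\in\Lambda_3$. The mean of
  $e_{\id{q}}$ on $x+\id{d}\id{b}_3$ is $e_{\id{q}}(x)$ if
  $\id{q}\mid\id{d}$, and $0$ otherwise. Counting lattice points, we see
  that $f^\sharp$ satisfies \eqref{eq:SW} for the modulus $\id{d}$ with
  the same main term as $f_3$. So for every $B$, and for $\psi$ as in the
  lemma,
  \begin{equation}
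  \label{eq:flat}
    \sum_{v\in x+\id{d}\id{b}_3}f^\flat(v)\psi(v/V)\ll_B V^d(\log T)^{-B}.
  \end{equation}

  \emph{The second moment.} Fix a Lipschitz function $W\ge0$ on $A_\infty$
  with compact support, such that $W(\eta/T)\ge1$ on the support of $f_2$.
  For $\xi,\xi'\in\XX$ put
  \[
    C(\xi,\xi')=\sum_{\eta\in\Lambda_2}W(\eta/T)\,
    f^\flat(\iota(\xi\eta))\,f^\flat(\iota(\xi'\eta)).
  \]
  Let $D\in K$ be the determinant of the $K$-linear map
  $L:\eta\mapsto(\iota(\xi\eta),\iota(\xi'\eta))$ in the basis $1,\theta$.

  Suppose that $D\ne0$. The entries of $L$ lie in a fixed fractional ideal
  and have size $O(X)$. Hence there is a fixed positive integer $m_0$ such
  that $\id{d}=(m_0D)$ is integral, and such that $L(\Lambda_2)$ is stable
  under translation by $\id{d}\id{b}_3\times\{0\}$. We have
  $N\id{d}\ll X^{2d}$, so $N\id{d}\le Q$. Since $N\id{d}\ge1$, every
  conjugate of $D$ has size $\gg X^{-2d}$. Therefore $W(\eta/T)$, as a
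  function of $L(\eta)/V$, has Lipschitz constant $X^{O(1)}$. Write
  $L(\eta)=(v,v')$. There are $O(V^d)$ values of $v'$ in the support of
  $f^\flat$, and $f^\flat(v')\ll Q$. For each of them $v$ runs over at
  most $Q$ cosets of $\id{d}\id{b}_3$. By \eqref{eq:flat},
  \[
    C(\xi,\xi')\ll_B T^{2d}(\log T)^{-B}\quad\text{for every }B.
  \]

  Suppose that $D=0$. Then $\xi'\in K\xi$, which happens for $O(X^{3d})$
  pairs. The functions $\eta\mapsto e_{\id{q}}(\iota(\xi\eta))$ are
  periodic and mutually orthogonal, with mean squares
  $1/\#(\Om/\id{q})^\times$. The sum of these for $N\id{q}\le Q$ is
  $O(\log Q)$. As $f_3\ll\log T$, we get
  $C(\xi,\xi)\ll T^{2d}(\log T)^2$. By the Cauchy--Schwarz inequality the
  same bound holds for $C(\xi,\xi')$.

  Altogether $\sum_{\xi,\xi'}C(\xi,\xi')\ll X^{3d}T^{2d}(\log T)^2$. Since
  $\sum_\eta f_2(\eta)^2\ll T^{2d}(\log T)^4$, another use of the
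  Cauchy--Schwarz inequality gives
  \begin{equation}
  \label{eq:error}
    \sum_{\eta\in\Lambda_2}f_2(\eta)\sum_{\xi\in\XX}f^\flat(\iota(\xi\eta))
    \ll X^{3d/2}T^{2d}(\log T)^3=\frac{X^{2d}T^{2d}}{\log T}.
  \end{equation}

  \emph{Conclusion.} The right hand side of \eqref{eq:error} is
  $o(T^{2d}\#\XX)$. By \eqref{eq:main}, some $\xi\in\XX$ satisfies
  $\sum_\eta f_2(\eta)f_3(\iota(\xi\eta))\gg T^{2d}$. Each term is
  $O((\log T)^3)$, and each non-zero term gives an $\eta$ satisfying (1)
  and (2).

  If $k\neq1$, the primes below $\xi,\eta,v$ have norms of order $X^{2d}$,
  $T^{2d}$ and $V^d$. If $k=1$, the orders are $X^d,X^d,T^d,T^d$ and
  $V^d$. In this case the two primes of $\xi$ are distinct by the choice
  of $\XX$, and so are those of $\eta$, because a common prime would
  divide $v$. This proves (3). Finally, $\eta$ lies in a fixed compact
  subset of $A_f^\times$ and $\eta/T$ in one of $A_\infty^\times$, so its
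  primes leave only $O(1)$ possibilities for it.
\end{proof}

\section{Application to cubic twists}

For $\alpha=u+v\theta$ put $\nu(\alpha)=\iota(\alpha)\norm(\alpha)$, a
cubic form in $u$ and $v$. If $n=\nu(\alpha)\ne0$, then $E_n$ has the point
\begin{equation}
\label{eq:point}
  P=\bigl(\norm(\alpha),\,u\norm(\alpha)\bigr),
\end{equation}
which does not lie in $E_n[\phi]$.

\begin{thm}
\label{thm:main}
  Let $K$ be a number field and let $k\in K^\times$. For large $Y$ there
  are $\gg Y^{2/3}/(\log Y)^{19}$ classes $n\in K^\times/(K^\times)^3$
  with $N\id{f}(n)\le Y$ such that $E_n(K)$ has rank one over
  $\End_K(E_n)$ and $\Sha(E_n)[3^\infty]$ is finite. One can also require
  $\Sha(E_n)[3]=0$, unless $\omega\notin K$ and $-3k$ is a square in $K$.
\end{thm}
\begin{proof}
  Multiplying $k$ by a square only relabels the family, and changes
  $N\id{f}(n)$ by a bounded factor. If $\omega\notin K$ and $-3k$ is a
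  square, we replace $E_n$ by $E'_n$, that is, $k$ by the square $-27k$.
  This preserves the rank and the finiteness of $\Sha[3^\infty]$. So we
  may assume Hypothesis~\ref{hypo:k}, and under it we will obtain
  $\Sha(E_n)[3]=0$. We refer to the cases (a)--(d) of
  Proposition~\ref{prop:datum}.

  \emph{The local datum.} Let $\bn$ be given by
  Proposition~\ref{prop:datum}. Let $\Omega/K$ be a finite Galois
  extension containing $\omega$ and $\sqrt k$, over which every class of
  $H(\bn)$ becomes trivial. In case (d) we also take it as in
  Section~\ref{ss:pairing}. Add places to $S$, with $n_w=1$, so that
  $\Omega/K$ is unramified outside $S$ and the rings of $S$-integers of
  $K$ and $K(\sqrt k)$ are principal. If $\omega\notin K$, add one more
  prime $\id{q}$, with $\chi(\id{q})=1$, $\varepsilon(\id{q})=-1$ and
  $n_{\id{q}}=1$.

  \emph{The elements $\xi_0$ and $v_0$.} By Lemma~\ref{lemma:cheb} and
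  Chebotarev's theorem we can choose $S$-primes $\xi_0$ of $A$ and $v_0$
  of $K$ as follows.
  \begin{itemize}
  \item If $k\ne1$, the prime of $v_0$ has $\chi=-1$ and $\varepsilon=1$.
    The group $H(\bn)$, of dimension one, is non-trivial at the prime
    below $\xi_0$. If $\omega\notin K$, the latter prime has
    $\varepsilon=-1$.
  \item If $k=1$, the evaluations at the Frobenius elements of the three
    primes of $\xi_0$ and $v_0$ form a basis of the dual of $H(\bn)$. If
    $\omega\notin K$, these three primes have $\varepsilon=-1$.
  \end{itemize}
  These conditions depend only on the types of $\xi_0$ and $v_0$.

  \emph{The elements $\alpha$ and $\eta_0$.} For a finite place $w\in S$
  take $\alpha_w=1+x\theta$, with $x$ a small element of
  $n_w(K_w^\times)^3$. Then $\nu(\alpha_w)=x(1-kx^2)$ equals $n_w$ modulo
  cubes. At the archimedean places take any small $x\ne0$. Multiplying
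  $\alpha_w$ by $v_0/x$ changes $\nu(\alpha_w)$ by a cube. We obtain
  $\alpha\in A_S^\times$ with $\iota(\alpha)=v_0$, and we choose an
  $S$-prime $\eta_0\in\alpha\xi_0^{-1}U_A$.

  If $\omega\notin K$ we need $\varepsilon=-1$ at the primes below
  $\eta_0$. By the reciprocity law, the value of $\varepsilon$ at such a
  prime is the product of the quadratic Hilbert symbols
  $(-3,\alpha\xi_0^{-1})$ over the places above $S$ of the corresponding
  factor of $A$. At the two places of $A$ above $\id{q}$, this symbol
  records the parity of the valuation. Now
  $A\otimes K_{\id{q}}=K_{\id{q}}\times K_{\id{q}}$, and $\iota$ is a unit
  times the difference of the coordinates. Let $j=\ord_{\id{q}}(v_0)$.
  Keeping $\iota(\alpha_{\id{q}})=v_0$, we can give the coordinates of
  $\alpha_{\id{q}}$ any of the valuations
  \[
    (j-6,j-6),\quad(j-3,j-3),\quad(j,j+3),\quad(j+3,j).
  \]
  All four pairs of parities occur, so one choice gives the required
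  signs. In each case $3\mid\ord_{\id{q}}\nu(\alpha_{\id{q}})$. We replace
  $n_{\id{q}}$ by $\nu(\alpha_{\id{q}})$, which does not change $H(\bn)$
  or $H^*(\bn)$.

  \emph{A correction in case \textup{(d)}.} Let
  $\sigma_1,\dots,\sigma_5\in G_K$ be Frobenius elements at the primes of
  $\xi_0,\eta_0,v_0$, the last one belonging to $v_0$. By
  Lemma~\ref{lemma:commutator} there is $\tau$ in the commutator subgroup
  of $G_K$ such that
  \begin{equation}
  \label{eq:nondeg}
    B_{\bn}+\beta_{\sigma_1}+\dots+\beta_{\sigma_4}+\beta_{\tau\sigma_5}
    \quad\text{is non-degenerate.}
  \end{equation}
  Let $\id{m}$ be an ideal supported on $S$ such that the totally positive
  elements congruent to $1$ modulo $\id{m}$ lie in $U_K$. Choose a prime
  outside $S$, of prime norm, with Frobenius $\tau\sigma_5$ in the
  compositum of $\Omega$ and the narrow ray class field modulo $\id{m}$.
  It has the same ray class as the prime of $v_0$, so it is the prime of
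  an $S$-prime in $v_0U_K$. We replace $v_0$ by this element. The earlier
  conditions on its type only involve characters of $G_K$, so they still
  hold.

  \emph{The twists.} Apply Theorem~\ref{thm:primes}, with a neighbourhood
  $\UU$ on which $\nu$ is invertible and constant modulo cubes. Put
  $n=\nu(\xi\eta)$. Then $n$ agrees with $\bn$. The set $R(n)$ consists of
  the primes below $\xi$, $\eta$ and $v$, and $n$ has valuation one at
  each of them. Taking $T^{3d}$ to be a small multiple of
  $Y/(\log Y)^{24}$, we obtain $\gg Y^{2/3}/(\log Y)^{19}$ classes $n$
  with $N\id{f}(n)\le Y$.

  Lemma~\ref{lemma:local}(2), applied to two primes of $R(n)$ with
  different residue characteristics, shows that the torsion of $E_n(K)$
  lies in $E_n[\phi]$. So the point \eqref{eq:point} has infinite order.
  Hence $r=\rank_\ZZ E_n(K)$ is at least $1$, and at least $2$ if
  $\omega\in K$.

  \emph{The upper bound.} We use Proposition~\ref{prop:bound}. The choice
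  of types gives $Z=0$ in all cases. The sum of the dimensions of
  $H^0(K_{\id{p}},M)$ over $R(n)$ is $2$ if $k\ne1$, and $5$ if $k=1$.
  Therefore
  \[
    \dim\Sel^*(n)/Z^*\le\begin{cases}1&\text{if }k\ne1,\\
      2&\text{if }k=1.\end{cases}
  \]

  In cases (a) and (b), Remark~\ref{rem:selfdual} gives $Z^*=0$ and
  $\Sel(n)\simeq\Sel^*(n)$. The left hand side of \eqref{eq:rank} is at
  most $2$ in case (a) and at most $4$ in case (b), while
  $H^0(K,M\oplus M^*)$ has dimension $0$ and $2$ respectively. So $r=2$,
  and $\Sha(E_n)[\phi]$ and $\Sha(E_n')[\hat\phi]$ vanish. Hence so does
  $\Sha(E_n)[3]$.

  In cases (c) and (d) we have $H^0(K_{\id{p}},M^*)=0$ for all
  $\id{p}\in R(n)$, so $\Sel(n)=0$. In case (c) we also have $Z^*=0$,
  since $h^*=0$. Then \eqref{eq:rank} gives $r=1$ and $\Sha(E_n)[3]=0$.

  In case (d) we have $Z^*=H^*(\bn)$. By \eqref{eq:exact},
  \eqref{eq:nondeg} and Proposition~\ref{prop:pairing}, the map
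  \begin{equation}
  \label{eq:inject}
    \Sel_3(E_n)\longrightarrow\Sel^*(n)/H^*(\bn)
  \end{equation}
  is injective, so $\dim\Sel_3(E_n)\le2$. On the other hand
  $E_n(K)/3E_n(K)$ has dimension $r+1\ge2$. Again $r=1$ and
  $\Sha(E_n)[3]=0$.
\end{proof}

\begin{coro}
\label{coro:fermat}
  Let $K$ be a number field with $\omega\notin K$. For every sufficiently
  large integer $m$ there are infinitely many $n\in K^\times/(K^\times)^3$
  for which the elliptic curve $x^3+y^3=n$ has rank one over $K$ and
  $3$-primary Tate--Shafarevich group isomorphic to $(\ZZ/3)^{2m}$.
\end{coro}
\begin{proof}
  For $k=1$ the curve $x^3+y^3=n$ is isomorphic to $E'_{4n}$, so it is
  enough to treat the curves $E_n'$. Take the twists constructed in case
  (d), with $h^*=2m$. Since $\Sha(E_n)[3^\infty]=0$, the group
  $\Sha(E_n')[3^\infty]$ is killed by $\hat\phi$. It is therefore the
  quotient of $\Sel^*(n)$ by the image of $E_n(K)$, which is also the
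  image of $\Sel_3(E_n)$. The map \eqref{eq:inject} is bijective, by
  comparing dimensions. So this quotient is isomorphic to $H^*(\bn)$.
\end{proof}

\begin{remark}
  The exponent $19$ has not been optimized. The lower bound depends on $K$
  and $k$, and it is ineffective because of Theorem~\ref{thm:mitsui}.
\end{remark}

\section{Examples}

\begin{exm}
  The point \eqref{eq:point} does not by itself determine the rank. Let
  $K=\QQ$ and $k=1$. For $\alpha=(a,b)\in\QQ\times\QQ$ we have
  $\nu(\alpha)=ab(a-b)/2$, and $E_{\nu(\alpha)}$ is isogenous to
  $x^3+y^3=ab(a-b)$. The pairs $(3,1)$ and $(5,2)$ give $x^3+y^3=6$ and
  $x^3+y^3=30$. By the tables of \cite{Sel}, their ranks are $1$ and $2$.
\end{exm}

\begin{exm}
\label{exm:large}
  The exception in Theorem~\ref{thm:main} cannot be removed. Let $K$ be a
  totally real field of degree $d$ containing $\sqrt6$, and let $k=1$.
  Since $-2$ is a square in $\QQ_3$, every $3$-adic completion of $K$
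  contains $\omega$. The Greenberg--Wiles formula
  \cite[Proposition 2.3.5]{MR04} gives
  \[
    \dim\Sel^*(n)-\dim\Sel(n)
    =-1+\sum_w\bigl(\dim\LL_w^*(n)-\dim H^0(K_w,\mu_3)\bigr).
  \]
  A place with $\omega\notin K_w$ contributes a non-negative term. If
  $\omega\in K_w$, then $\LL_w^*(n)$ has half the dimension of
  $K_w^\times/(K_w^\times)^3$, by Remark~\ref{rem:selfdual}. Such a place
  contributes $[K_w:\QQ_3]/2$ if $w\mid3$, and $0$ otherwise. Hence
  \[
    \dim\Sel^*(n)\ge d/2-1\quad\text{for every }n\in K^\times.
  \]
  If $E_n(K)$ has rank one, its image in $\Sel^*(n)$ has dimension at most
  $2$. So every curve $x^3+y^3=n$ of rank one over $K$ has
  $\dim\Sha[3]\ge d/2-3$. For $d\ge8$, descent by the $3$-isogeny alone
  never gives the bound $\rank\le1$ in this family, and the integer $m$ in
  Corollary~\ref{coro:fermat} cannot be zero.
\end{exm}

\begin{thebibliography}{ABHS25}

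\bibitem[AW26]{AW}
N.~Achenjang and K.~Woo,
\emph{Prime values of linear forms and a quadratic form: one proof and two
arithmetic applications}, arXiv:2611.16062.

\bibitem[ABHS25]{ABHS}
L.~Alp\"oge, M.~Bhargava, W.~Ho and A.~Shnidman,
\emph{Rank stability in quadratic extensions and Hilbert's tenth problem
for the ring of integers of a number field}, arXiv:2501.18774.

\bibitem[ABS22]{ABS}
L.~Alp\"oge, M.~Bhargava and A.~Shnidman,
\emph{Integers expressible as the sum of two rational cubes}, with an
appendix by A.~Burungale and C.~Skinner, arXiv:2210.10730.

\bibitem[Deu35]{Deu}
M.~Deuring, \emph{\"Uber den Tschebotareffschen Dichtigkeitssatz},
Math. Ann. \textbf{110} (1935).

\bibitem[DD09]{DD}
T.~Dokchitser and V.~Dokchitser,
\emph{Elliptic curves with all quadratic twists of positive rank},
Acta Arith. \textbf{137} (2009).

\bibitem[FI97]{FI}
\'E.~Fouvry and H.~Iwaniec, \emph{Gaussian primes},
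Acta Arith. \textbf{79} (1997).

\bibitem[GS24]{GS}
B.~Green and M.~Sawhney, \emph{Primes of the form $p^2+nq^2$},
arXiv:2410.04189.

\bibitem[HB85]{HB}
D.~R.~Heath-Brown, \emph{The ternary Goldbach problem},
Rev. Mat. Iberoamericana \textbf{1} (1985).

\bibitem[HTP26]{H10}
\emph{Hilbert's tenth problem over number fields}, arXiv:2612.08971.

\bibitem[Kai22]{Kai22}
W.~Kai, \emph{Notes on Mitsui's Prime Number Theorem with Siegel zeros},
arXiv:2209.11816.

\bibitem[Kai23]{Kai23}
W.~Kai, \emph{Linear patterns of prime elements in number fields},
arXiv:2306.16983.

\bibitem[KM25]{KM}
P.~Koymans and A.~Morgan, \emph{Constructing Jacobians of rank $1$},
arXiv:2509.24937.

\bibitem[KP24]{KP24}
P.~Koymans and C.~Pagano,
\emph{Hilbert's tenth problem via additive combinatorics},
arXiv:2412.01768.

\bibitem[KP25]{KP25}
P.~Koymans and C.~Pagano,
\emph{Elliptic curves of rank one over number fields}, arXiv:2505.16910.

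\bibitem[MR04]{MR04}
B.~Mazur and K.~Rubin, \emph{Kolyvagin systems},
Mem. Amer. Math. Soc. \textbf{168} (2004).

\bibitem[MR10]{MR10}
B.~Mazur and K.~Rubin,
\emph{Ranks of twists of elliptic curves and Hilbert's tenth problem},
Invent. Math. \textbf{181} (2010).

\bibitem[Mil06]{Mil}
J.~S.~Milne, \emph{Arithmetic duality theorems}, second edition, 2006.

\bibitem[Mit56]{Mit}
T.~Mitsui, \emph{Generalized prime number theorem},
Jap. J. Math. \textbf{26} (1956).

\bibitem[Mor23]{Mor}
A.~Morgan, \emph{Hasse principle for Kummer varieties in the case of
generic $2$-torsion}, arXiv:2309.02374.

\bibitem[MS21]{MS}
A.~Morgan and A.~Smith,
\emph{The Cassels--Tate pairing for finite Galois modules},
arXiv:2103.08530.

\bibitem[OA26]{OA}
OpenAI, \emph{The Selmer converse for elliptic curves at every prime},
preprint, 2026, github.com/openai/math.

\bibitem[Sel51]{Sel}
E.~S.~Selmer, \emph{The Diophantine equation $ax^3+by^3+cz^3=0$},
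Acta Math. \textbf{85} (1951).

\bibitem[SS23]{SS}
A.~N.~Skorobogatov and E.~Sofos,
\emph{Schinzel Hypothesis on average and rational points},
Invent. Math. \textbf{231} (2023).

\bibitem[Smi16]{Smi}
A.~Smith, \emph{Governing fields and statistics for $4$-Selmer groups and
$8$-class groups}, arXiv:1607.07860.

\bibitem[WZ26]{WZ}
H.~Wu and L.~Zhu, \emph{Rank-two twists of the Fermat cubic with
$3$-primary Tate--Shafarevich group $(\ZZ/3\ZZ)^{2m}$}, arXiv:2611.29541.

\bibitem[Zyw25]{Zyw25}
D.~Zywina, \emph{Rank one elliptic curves and rank stability},
arXiv:2505.16960.

\bibitem[Zyw26]{Zyw26}
D.~Zywina, \emph{On the infinitude of elliptic curves over a number field
with prescribed small rank}, arXiv:2602.10865.

\end{thebibliography}

\end{document}
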